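\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm,dsfont,enumitem}
\usepackage[textwidth=6in,textheight=9in,centering]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathds 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jap}[1]{\langle #1\rangle}

\title[Non-uniqueness for the one-dimensional Boltzmann equation]
{Non-uniqueness of finite-entropy solutions to the Boltzmann equation in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that solutions of the hard-sphere Boltzmann equation in one space dimension with finite mass, energy and entropy are not unique. For a dense set of data, including data arbitrarily close to equilibrium, we construct a solution from which another one branches off at every time of an interval. On this interval all the solutions have integrable collision terms and satisfy the local conservation laws and the entropy inequality. The proof applies a decomposition with a loss potential to the nonlinear equation, at infinitely many scales at once.
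\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\T=\R/\mathbb Z$ and $T>0$. The subject of this paper is the Boltzmann equation for hard spheres in one space dimension,
\begin{equation}\label{eq:B}
(\partial_t+v_1\partial_x)f+\ell_f f=Q^+(f,f),\qquad (t,x,v)\in(0,T)\times\T\times\R^3.
\end{equation}
The loss potential and the gain term are
\[
\ell_\psi(v)=\int|v-w|\psi(w)\dd w,\qquad
Q^+(\psi,\tilde\psi)(v)=\iint|v-w|\,\psi(v')\tilde\psi(w')\dd\sigma\dd w,
\]
where $\dd\sigma$ is the uniform probability measure on $\mathbb S^2$ and
\[
v'=\tfrac12(v+w+|v-w|\sigma),\qquad w'=\tfrac12(v+w-|v-w|\sigma).
\]
The entropy is $H(f)=\int f\log f\dd(x,v)$, and its dissipation is
\[
D(f)=\frac14\int|v-w|\big(f(v')f(w')-f(v)f(w)\big)\log\frac{f(v')f(w')}{f(v)f(w)}\dd(x,v,w,\sigma).
\]

We call a nonnegative $f\in C([0,T];L^1_{x,v})$ an \emph{admissible solution} if, for some $\alpha>0$,
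\begin{equation}\label{eq:adm}
e^{\alpha|v|^2}f\in L^\infty_tL^1_{x,v},\qquad
e^{\alpha|v|^2}\big(Q^+(f,f)+\ell_ff\big)\in L^1_{t,x,v},
\end{equation}
if \eqref{eq:B} holds in the sense of distributions, and if
\begin{equation}\label{eq:H}
H(f(t))+\int_0^tD(f(s))\dd s\le H(f(0))<\infty,\qquad 0\le t\le T.
\end{equation}
An admissible solution is a renormalised solution in the sense of DiPerna and Lions. By \eqref{eq:adm}, one may integrate \eqref{eq:B} against $1$, $v$ and $|v|^2$, so mass, momentum and energy are conserved locally and globally. We show that these properties do not determine the solution.

\begin{thm}[Non-uniqueness in one space dimension]\label{thm:main}
Let $\alpha,A>0$ and let $g=g(x,v)$ be measurable with $0\le g\le Ae^{-3\alpha|v|^2}$. There is $T>0$, depending only on $\alpha$ and $A$, with the following property. For every $\varepsilon>0$, there are a function $a\ge0$ supported in $\{|x|+|v|\le\varepsilon\}$, with
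\begin{equation}\label{eq:small}
\int a\,\exp\Big(\tfrac14\sqrt{\log(1+a)}\Big)\dd(x,v)\le\varepsilon,
\end{equation}
and admissible solutions $f^\theta$, $0\le\theta\le T$, on $[0,T]$ with the same initial value $g+a$, such that
\begin{equation}\label{eq:branch}
\sup\{t\,;\ f^\theta=f^{\theta'}\text{ on }[0,t]\}=\theta,\qquad 0\le\theta<\theta'\le T.
\end{equation}
Moreover, $f^0$ and $f^T$ are limits in $C([0,T];L^1_{x,v})$ of bounded solutions whose initial energies and entropies converge to those of $g+a$.
\end{thm}

\begin{rem}
By \eqref{eq:small}, $a$ is small in $L(\log L)^k$ for every $k$. Taking for $g$ a truncation of a given datum, we see that data with a continuum of solutions are dense among the data on $\T\times\R^3$ with finite mass, energy and entropy. If $g$ is a Maxwellian, we obtain such data with arbitrarily small relative entropy. The last assertion shows that the solution map on bounded data has no continuous extension to data with finite entropy.
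\end{rem}

\begin{rem}
The $f^\theta$ are also solutions on $\T^3\times\R^3$, and they extend to all times as renormalised solutions by \cite{DL89,DL91}. We prove \eqref{eq:adm} only up to time $T$. The function $a$ belongs to no $L^p$ with $p>1$, and the proof uses that the collision kernel is homogeneous of degree one.
\end{rem}

DiPerna and Lions \cite{DL89} constructed global solutions for all data with finite mass, energy and entropy, and left their uniqueness open. Uniqueness holds as long as a strong solution exists \cite{Lions}. In the spatially homogeneous case, it holds among solutions that conserve energy \cite{MW} and fails otherwise \cite{Wen}. On $\T^3$ it was disproved very recently in \cite{OA1,OA2}, which are the works closest to ours. Each constructs two solutions with the same datum, and in \cite{OA2} these obey the local conservation laws for all times. Those theorems are stated without any symmetry, so they do not decide the one-dimensional problem.

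In one dimension the known results point towards well-posedness. For kernels truncated at small relative velocities there is an $L^1$ theory for large data \cite{Ark,Cer95}, and strong solutions are global and unique \cite{BCP,Wyn}. Weak solutions without this truncation were obtained in \cite{Cer05}. For hard spheres, Zhu \cite{Zhu} has just proved that pointwise bounds propagate on every finite time interval, with no smallness assumption. Theorem~\ref{thm:main} settles the uniqueness problem in the finite-entropy class in the negative. It also gives an independent proof of non-uniqueness on $\T^3$.

The perturbation $a$ behaves like a row of dominoes. It consists of thin, cold, disjoint sheets of gas which accumulate at $x=0$. The $j$-th sheet has mass $m_j=(3/4)^j$ and slides parallel to itself with speed $r_j$, where $r_{j+1}\ll m_jr_j$. It is opaque to particles of speed $r_{j+1}$ and transparent to particles of speed $r_j$. Hence it turns one slow particle into two fast ones, and these are slow for the next sheet. The proof has the following steps.
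\begin{enumerate}[label=(\arabic*)]
\item We bound the density produced by one collision, with an exponential weight and uniformly in the loss potential.
\item We keep $n$ sheets. For each $j$, we split off the particles that have only collided at the scale $r_j$ or below. They solve a small-jump equation with a loss potential. This gives bounds that do not depend on $n$.
\item We show that small jumps alone leave the sheets intact.
\item We add a seed of mass $2m_{n+1}$ at time $\theta$. Following the large jumps along kinetic trajectories, we show that it destroys the sheets one after the other.
\item We let $n\to\infty$. The seed disappears and its effect remains.
\end{enumerate}

The decompositions in steps (2) and (3) resemble, and borrow their terminology from, the scheme of Auscher and Niebel \cite{AN}, who estimate fundamental solutions of linear kinetic equations with rough jump kernels. Following Meyer \cite{Mey}, they remove the large jumps from the gain term but keep them in the loss term. They bound the small-jump equation with exponential weights, uniformly in the loss potential, and restore the large jumps by Duhamel's formula. Keeping the full loss term suits our problem because the loss potential is unbounded and depends on the solution, while the small-jump equation still cannot create mass or energy.

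The role of their Nash estimate is played here by the angular averaging estimate of Biryuk, Craig and Panferov \cite{BCP}, of which step (1) is a weighted form. Gaussian weights that decrease in time are classical in the local theory \cite{Lan,KS}. The collision count in step (5) adapts ideas of Bony \cite{Bony} and Cercignani \cite{Cer95,Cer05}. That an infinite chain of collisions can start by itself is familiar from infinite systems of hard spheres \cite{Lan}, and we claim no novelty for the general plan of amplifying a vanishing seed through infinitely many scales.

\subsection*{Declaration of AI use}
This paper was written by an AI system.

\section{Bounded solutions and their limits}

\subsection{Collisions and the propagator with loss}

We fix $\alpha$, $A$ and $g$ as in Theorem~\ref{thm:main}. Constants $C$ depend only on $\alpha$ and $A$, all times belong to $[0,1]$, and inequalities between functions hold almost everywhere. We write $\jap v=(1+|v|^2)^{1/2}$ and identify $\T$ with $[-\frac12,\frac12)$.

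The bilinear map $Q^+$ is symmetric, as one sees by changing $\sigma$ to $-\sigma$. The involution $(v,w,\sigma)\mapsto(v',w',\frac{v-w}{|v-w|})$ preserves the measure and $|v-w|$, so that
\begin{equation}\label{eq:weak}
\int Q^+(\psi,\tilde\psi)\varphi\dd v=\int|v-w|\,\psi(v)\tilde\psi(w)\varphi(v')\dd(v,w,\sigma).
\end{equation}
For every $u\in\R^3$,
\begin{equation}\label{eq:energy}
|v'-u|^2+|w'-u|^2=|v-u|^2+|w-u|^2.
\end{equation}
Since $\sigma_1$ is uniformly distributed on $[-1,1]$,
\begin{equation}\label{eq:unif}
v_1'\text{ is uniform on the interval of length }|v-w|\text{ centred at }\tfrac12(v_1+w_1).
\end{equation}

Given $f\ge0$, we define the propagator with loss and the Duhamel operator by
\begin{align*}
(\Sigma(t,s)\psi)(x,v)&=\exp\Big(-\int_s^t\ell_f(t',x-(t-t')v_1,v)\dd t'\Big)\psi(x-(t-s)v_1,v),\\
(\cD S)(t)&=\int_0^t\Sigma(t,s)S(s)\dd s.
\end{align*}
Both preserve positivity and commute with multiplication by functions of $v$. For $\psi\ge0$ we have the mass balance
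\begin{equation}\label{eq:balance}
\|\Sigma(t,s)\psi\|_1+\int_s^t\!\int\ell_f(t')\,\Sigma(t',s)\psi\dd(x,v)\dd t'=\|\psi\|_1.
\end{equation}
For a weight $\omega=\omega(v)\ge0$, we put
\[
\gamma(t,v)=e^{\alpha(2-t)|v|^2},\qquad
[\psi]_\omega(t,x)=\int\omega(v)\gamma(t,v)\psi(t,x,v)\dd v,\qquad[\psi]=[\psi]_1.
\]

\subsection{Existence and compactness}

The next statement is of a classical type. It is proved in Appendix~\ref{app}.

\begin{prop}[Bounded solutions]\label{prop:local}
Let $W=\jap v^6\gamma$, $0\le s<1$ and $\psi\ge0$ with $W(s)\psi\in L^\infty$. The equation
\begin{equation}\label{eq:mild}
f(t)=\Sigma(t,s)\psi+\int_s^t\Sigma(t,t')Q^+(f,f)(t')\dd t'
\end{equation}
has a unique maximal solution $f\ge0$, on an interval $[s,s^*)$ with $s^*\le1$, such that $Wf$ is bounded on compact subintervals. If $[f]_{\jap v^6}$ is bounded on $[s,s^*)\times\T$, then $s^*=1$. The solution satisfies \eqref{eq:B}, conserves mass and energy, and obeys the entropy inequality between any two times.
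\end{prop}

We pass to the limit with the stability theorem of DiPerna and Lions \cite{DL89}, in the strong form due to Lions \cite{Lions}, on the torus.

\begin{thm}[Compactness]\label{thm:DL}
Let $f^n$ be renormalised solutions on $[t_0,t_1]$ with
\[
\sup_n\Big(\sup_t\int f^n(1+|v|^2+|\log f^n|)\dd(x,v)+\int_{t_0}^{t_1}D(f^n)\dd t\Big)<\infty.
\]
If $f^n(t_0)$ converges in $L^1_{x,v}$, then a subsequence of $f^n$ converges in $C([t_0,t_1];L^1_{x,v})$ to a renormalised solution.
\end{thm}

We also recall from \cite{DL89} that renormalised and distributional solutions are the same when $Q^+(f,f)$ and $\ell_ff$ are integrable.

\section{Weighted bounds for one jump}

For $S=S(t,x)\ge0$, we set
\[
(\cG S)(t,x)=\int_0^t\int_\R e^{-\alpha(t-s)\xi^2}S(s,x-(t-s)\xi)\dd\xi\dd s.
\]
This is the convolution with the kernel $t^{-1}e^{-\alpha x^2/t}$, which is integrable on $(0,1)\times\R$. Hence, if $S$ is bounded, $\cG S$ is continuous and vanishes at $t=0$.

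\begin{lem}[One jump]\label{lem:jump}
Let $\psi,\tilde\psi\ge0$ and assume $\omega(v')\le\sum_i\omega_i'(v)\omega_i''(w)$ for all $v,w,\sigma$. Then, for any nonnegative loss potential,
\[
[\cD Q^+(\psi,\tilde\psi)]_\omega\le\sum_i\cG\big([\psi]_{\omega_i'}[\tilde\psi]_{\omega_i''}\big).
\]
\end{lem}

\begin{proof}
Put $S=\sum_i[\psi]_{\omega_i'}[\tilde\psi]_{\omega_i''}$ and fix a time $s$ and a position. By \eqref{eq:energy}, $\gamma(s,v')\le\gamma(s,v)\gamma(s,w)$. By \eqref{eq:unif}, $|v-w|\int\varphi(v_1')\dd\sigma\le\int_\R\varphi$ for $\varphi\ge0$. Thus \eqref{eq:weak} gives $\int\varphi(v_1)\,\omega\gamma\, Q^+(\psi,\tilde\psi)\dd v\le S\int_\R\varphi$, that is,
\[
\int_{\R^2}\omega(v)\gamma(s,v)Q^+(\psi,\tilde\psi)\dd(v_2,v_3)\le S\qquad\text{for almost every }v_1.
\]
We bound the exponential factor in $\Sigma(t,s)$ by one, use $\gamma(t,v)\le e^{-\alpha(t-s)v_1^2}\gamma(s,v)$, and integrate in $v_1$ and $s$.
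\end{proof}

We shall apply the lemma to three kinds of weights. By \eqref{eq:energy},
\begin{align}
\omega(v')&\le\omega(v)\omega(w)&&\text{for }\omega=1\text{ and }\omega=1+|v|/r,\label{eq:w1}\\
\omega(v')&\le4\omega(v)+4\omega(w)&&\text{for }\omega=\min(|v|^6,N),\label{eq:w2}\\
\omega(v')&\le\omega(v)+\omega(w)&&\text{for }\omega=|v-u|^2.\label{eq:w3}
\end{align}

\begin{lem}[Logarithmic bound]\label{lem:log}
If $0\le S\le K$ and $\int_\T S(s,x)\dd x\le M$ for $s\le t$, then
\[
(\cG S)(t,x)\le C\min\big\{K\sqrt t,\ M\log(2+K/M)\big\}.
\]
\end{lem}

\begin{proof}
The integral in $\xi$ is at most $CK(t-s)^{-1/2}$. Substituting $y=(t-s)\xi$ and summing over periods, we see that it is also at most $CM(t-s)^{-1}$. We integrate the minimum of these bounds.
\end{proof}

\section{The sheets and the small-jump equations with loss potential}

\subsection{The initial datum}

For $j\ge1$, we define a mass, a time, a speed, a thickness and a density by
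\[
m_j=\Big(\frac34\Big)^j,\quad \tau_j=\frac1{(j!)^3},\quad r_1=1,\quad r_{j+1}=\frac{m_jr_j}{j},\quad
d_j=\frac{\tau_jr_{j+1}}{j},\quad K_j=\frac{m_j}{d_j}.
\]
We also put $r_0=K_0=1$. Both $\log(1/r_j)$ and $\log(1/d_j)$ are asymptotic to $\frac12j^2\log\frac43$, and for $j\ge1$,
\begin{equation}\label{eq:sc1}
\tau_jr_jK_j=j^2,\qquad\tau_jr_{j+1}K_{j+1}=(j+1)^5,\qquad K_j\le m_jK_{j+1}.
\end{equation}
It follows that
\begin{equation}\label{eq:sc2}
\begin{aligned}
\sum_{i\ge j}r_i^6K_i&\le Cr_j^6K_j,&\qquad r_j^5K_j&\le Cm_j,\\
\tau_j\sum_{0\le i<j}r_iK_i&\le C/j,&\sum_{0\le i<j}K_i&\le Cm_jK_j.
\end{aligned}
\end{equation}

Let $J\ge10$ be a large integer. For $j\ge J$, we have
\[
d_{j+1}\le d_j/10,\qquad jd_j\le1/10,\qquad d_j\le r_{j+1}\le r_j/j.
\]
With $u_j=(0,r_j,0)$, the $j$-th sheet and the perturbation are
\[
a_j(x,v)=\frac{K_j}2\,\one_{\{d_j<|x|<2d_j\}}\frac{\one_{B(u_j,d_j^2)}(v)}{|B(u_j,d_j^2)|},\qquad a=\sum_{j\ge J}a_j.
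\]
The sheet $a_j$ has mass $m_j/2$ on each side of the origin. It lies in
\[
A_j=\{x\,;\ d_j/2\le|x|\le5d_j/2\},
\]
and these sets are disjoint. Since $a_j\le d_j^{-7}$ and $\frac72\log\frac43<1.01$, we have $\sqrt{\log(1+a_j)}\le1.1\,j$ for large $j$. As $1.1/4<\log\frac43$, both \eqref{eq:small} and the support condition hold if $J$ is large. We shall tell the solutions apart by the quantities
\[
\mu_j(\psi)=\int_{A_j\times B(u_j,r_j/2)}\psi\dd(x,v).
\]

\subsection{Approximation and decomposition}

Let $T\in(0,1)$, $n\ge J$ and $\theta\in[0,T]$. If $\theta<T$, we introduce the seed
\[
a_n^*(x,v)=\frac{2m_{n+1}}{d_n}\,\one_{\{|x|<d_n/2\}}\frac{\one_{B(0,r_{n+1})}(v)}{|B(0,r_{n+1})|},
\]
which has mass $2m_{n+1}$. If $\theta=T$, we take $a_n^*=0$. Let $f=f^{n,\theta}$ be the solution from Proposition~\ref{prop:local} with initial value $g+\sum_{j=J}^na_j$, restarted at time $\theta$ after adding $a_n^*$. From now on, $\Sigma$ and $\cD$ refer to this $f$. The index $0$ stands for the background $g$, and sums run over $\{0,J,J+1,\dots,n+1\}$. As long as it exists, $f$ satisfies
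\[
f=\sum_jp_j+\cD Q^+(f,f),
\]
where the particles that have not yet collided are given by
\[
p_0=\Sigma(t,0)g,\qquad p_j=\Sigma(t,0)a_j\quad(J\le j\le n),\qquad p_{n+1}=\one_{\{t\ge\theta\}}\Sigma(t,\theta)a_n^*.
\]
Let $\omega_j=1+|v|/r_j$. Comparison with free transport and \eqref{eq:sc1} give
\begin{equation}\label{eq:free}
[p_j]_{\omega_j}\le CK_j,\qquad[p_j]_{|v|^6}\le Cr_j^6K_j,\qquad[p_{n+1}]_{\omega_{n+1}}\le Cm_nK_{n+1}.
\end{equation}

For $J\le j\le n+1$, we define $F_j$ by iterating
\begin{equation}\label{eq:F}
F_j=\sum_{i\ge j}p_i+\cD Q^+(F_j,F_j),
\end{equation}
starting from zero. The iterates increase and stay below $f$. Their limits solve \eqref{eq:F} and satisfy $0\le F_{j+1}\le F_j\le f$. We put $F_{n+2}=0$ and $F_0=f$.

\begin{lem}[Small-jump equation with loss potential]\label{lem:F}
For $J\le j\le n+1$ and at all times,
\[
\int\big(1+|v|^2/r_j^2\big)F_j\dd(x,v)\le Cm_j.
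\]
\end{lem}

\begin{proof}
Away from the time $\theta$, equation \eqref{eq:F} reads
\[
(\partial_t+v_1\partial_x)F_j+V_jF_j=Q^+(F_j,F_j)-\ell_{F_j}F_j,\qquad V_j=\ell_{f-F_j}\ge0.
\]
The right-hand side has zero mass and energy. Hence the mass and energy of $F_j$ are at most those of $\sum_{i=j}^na_i+a_n^*$.
\end{proof}

Thus the jumps within $F_j$ are of typical size at most $r_j$, and all other collisions enter only through $V_j$. We now cut $f$ into the nonnegative layers
\[
f_0=f-F_J,\qquad f_j=F_j-F_{j+1}\quad(j\ge J).
\]
Subtracting consecutive equations \eqref{eq:F} and using the symmetry of $Q^+$, we obtain $f_j=p_j+h_j$ with
\begin{equation}\label{eq:h}
h_0=\cD Q^+(f_0,f+F_J),\qquad h_j=\cD Q^+(f_j,F_j+F_{j+1})\quad(j\ge J).
\end{equation}

\subsection{Bounds that do not depend on the number of sheets}

We set
\[
\varrho_j=[f_j]_{\omega_j},\qquad R_j=\sum_{i\ge j}\varrho_i,\qquad q_j=[F_j]_{|v|^6}.
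\]
The weights $\omega_j$ increase with $j$, so $[F_j]_{\omega_j}\le R_j\le R_0$.

\begin{prop}[Uniform bounds]\label{prop:bounds}
Let $T$ be small and $J$ be large, depending only on $\alpha$ and $A$. Then $f$ exists on $[0,T]$, and on this interval $\cG R_0\le\frac1{16}$ and
\begin{align}
\varrho_j&\le CK_j,& q_j&\le Cr_j^6K_j&&\text{for all }j,\label{eq:b1}\\
\int_\T\varrho_j\dd x&\le Cm_j,&[h_j]_{\omega_j}&\le Cj^2m_jK_j&&\text{for }j\ge J.\label{eq:b2}
\end{align}
\end{prop}

\begin{proof}
Let $t_1\le T$ lie in the interval of existence. Then $R_0$ is bounded on $[0,t_1]$. Assume that $\cG R_0\le\frac1{16}$ there. For a bounded function $y\ge0$ and a constant $y_0$, we then have
\begin{equation}\label{eq:absorb}
y\le y_0+8\,\cG(yR_0)\quad\Longrightarrow\quad y\le2y_0.
\end{equation}

\emph{Step 1: Pointwise bounds.} By \eqref{eq:h}, Lemma~\ref{lem:jump} and \eqref{eq:w1},
\begin{equation}\label{eq:hj}
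[h_j]_{\omega_j}\le2\,\cG(\varrho_jR_j).
\end{equation}
With \eqref{eq:free} and \eqref{eq:absorb}, this gives $\varrho_j\le CK_j$. Next, let $y=[F_j]_\omega$ with $\omega=\min(|v|^6,N)$. By \eqref{eq:F}, \eqref{eq:free}, \eqref{eq:sc2} and \eqref{eq:w2}, we have $y\le Cr_j^6K_j+8\,\cG(yR_0)$. We apply \eqref{eq:absorb} and let $N\to\infty$. This proves \eqref{eq:b1} on $[0,t_1]$.

\emph{Step 2: Integrated bounds.} Let $j\ge J$. For $|v|\le1$ we have $\gamma\le C$, and for $|v|>1$ we have $\omega_j\le2|v|^6/r_j$. Lemma~\ref{lem:F} and \eqref{eq:sc2} give
\[
\int_\T\varrho_j\dd x\le C\int\omega_jF_j\dd(x,v)+\frac2{r_j}\|q_j\|_\infty\le Cm_j.
\]
By Lemma~\ref{lem:log}, $\cG\varrho_j\le Cm_j\log(2+1/d_j)\le Cj^2m_j$. Summing, we find $\cG R_j\le Cj^2m_j$. Together with \eqref{eq:hj}, this proves \eqref{eq:b2} on $[0,t_1]$.

\emph{Step 3: Continuation.} Lemma~\ref{lem:log} also gives $\cG\varrho_0\le C\sqrt T$. Hence
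\[
\cG R_0\le C\sqrt T+CJ^2m_J\le\tfrac1{32}\qquad\text{on }[0,t_1],
\]
if $T$ is small and $J$ is large. As $\cG R_0$ is continuous and vanishes at $t=0$, our assumption holds up to time $T$ for as long as $f$ exists. There $[f]_{\jap v^6}\le C(R_0+q_0)\le CK_{n+1}$. By Proposition~\ref{prop:local}, $f$ exists on $[0,T]$.
\end{proof}

\section{Small jumps leave the sheets intact}

Before the seed is added, a finer decomposition is available. We keep in the gain term only the collisions inside a sheet that end close to its mean velocity.

\begin{prop}[Survival of the sheets]\label{prop:quiet}
If $T$ is small enough, depending only on $\alpha$ and $A$, then
\[
\mu_j(f(t))\ge\|p_j(t)\|_1\ge0.99\,m_j,\qquad J\le j\le n,\quad0\le t\le\theta.
\]
\end{prop}

\begin{proof}
We work on $[0,\theta)$, where $p_{n+1}=0$. The case $t=\theta$ follows from the continuity of $p_j$. Let $\chi_j$ be the indicator function of $B(u_j,d_j/2)$, and define $c_j$ by iterating
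\[
c_j=p_j+\cD\big(\chi_jQ^+(c_j,c_j)\big),
\]
starting from zero. The iterates increase, and by induction their sum over $J\le j\le n$ stays below $f$. They only contain velocities with $|v_1|\le d_j/2$, so at time $t$ they are supported within distance $td_j/2$ of $\{d_j\le|x|\le2d_j\}$. Thus $c_j$ is supported in $A_j\times B(u_j,d_j/2)$.

Put $c=\sum_jc_j$ and $z=f-c\ge0$. Since the $A_j$ are disjoint, $Q^+(c,c)=\sum_jQ^+(c_j,c_j)$. Therefore
\begin{equation}\label{eq:z}
z=p_0+\cD Q^+(z,f+c)+\sum_{j=J}^n(1-\chi_j)\,\cD Q^+(c_j,c_j).
\end{equation}

Let $e_j=[c_j]_{|v-u_j|^2}$. Lemma~\ref{lem:jump} with \eqref{eq:w1} and \eqref{eq:w3} gives
\[
[c_j]\le CK_j+\cG([c_j]R_0),\qquad e_j\le CK_jd_j^4+2\,\cG(e_jR_0).
\]
By \eqref{eq:absorb}, $[c_j]\le CK_j$ and $e_j\le CK_jd_j^4$. Since $1-\chi_j\le4|v-u_j|^2/d_j^2$, the same lemma yields
\[
\big[(1-\chi_j)\,\cD Q^+(c_j,c_j)\big]\le8d_j^{-2}\,\cG(e_jR_0)\le CK_jd_j^2\le Cm_j.
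\]
Hence \eqref{eq:z} implies $[z]\le C+2\,\cG([z]R_0)$, and so $[z]\le C$.

On $A_j\times B(u_j,d_j/2)$, we now have
\[
\ell_f=\ell_{c_j}+\ell_z\le d_j[c_j]+C[z]\le C.
\]
The free trajectories issued from the support of $a_j$ stay in this set. Thus $\|p_j(t)\|_1\ge e^{-CT}m_j$ and $\mu_j(f(t))\ge\mu_j(p_j(t))=\|p_j(t)\|_1$.
\end{proof}

The time $T$ is now fixed.

\section{Large jumps destroy the sheets}

In this section $\theta<T$. We consider the indices $J\le j\le n$ with $\theta+\tau_j\le T$, and we put $I_j=[\theta,\theta+\tau_j]$.

\begin{prop}[Chain reaction]\label{prop:chain}
If $J$ is large enough, depending only on $\alpha$ and $A$, then
\[
\mu_j(f(\theta+\tau_j))\le m_j/5
\]
for all these indices.
\end{prop}

Below, $o(1)$ denotes a quantity bounded by a sequence that tends to zero as $j\to\infty$ and depends only on $\alpha$ and $A$. Since $j\ge J$, we can make it small by enlarging $J$. The number of collisions between two populations during $I_j$ is
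\[
N_j(\psi,\tilde\psi)=\int_{I_j}\int\ell_{\tilde\psi}\,\psi\dd(x,v)\dd t=N_j(\tilde\psi,\psi).
\]
We decompose
\begin{equation}\label{eq:dec}
f=F_{j+1}+p_j+E_j,\qquad E_j=h_j+\sum_{i<j}f_i.
\end{equation}

\begin{lem}[Negligible collisions]\label{lem:E}
We have $[E_j]=o(1)K_j$, and $\tau_j\ell_{E_j}(t,x,v)=o(1)$ for $|v|\le2r_j$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:b1}, \eqref{eq:b2} and \eqref{eq:sc2}. For $i\le j$ and $|v|\le2r_j$, we have $|v-w|\le2r_i\omega_i(w)$. Hence, by \eqref{eq:sc1} and \eqref{eq:sc2},
\[
\tau_j\ell_{E_j}\le C\tau_jr_j\,j^2m_jK_j+C\tau_j\sum_{i<j}r_iK_i\le Cj^4m_j+C/j.\qedhere
\]
\end{proof}

We single out the large jumps in which a particle of the $j$-th sheet meets a slow particle. Let
\[
S_j=2\cdot\one_{I_j}\,Q^+\big(p_j,\,F_{j+1}\one_{\{|v|\le r_j/j\}}\big),\qquad b_j=\cD S_j.
\]
For the seed, let $S_{n+1}=\delta_\theta\otimes a_n^*$ and $b_{n+1}=p_{n+1}$. We regard the $S_j$ as measures in $(t,x,v)$ and write $\|S_j\|$ for their mass. By \eqref{eq:weak} and \eqref{eq:balance}, $\|S_j\|\le2m_j$. By \eqref{eq:energy}, the measure $S_{j+1}$ is supported in
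\begin{equation}\label{eq:supp}
I_{j+1}\times\{|x|\le d_j/2\}\times\{|v|\le2r_{j+1}\}.
\end{equation}
By \eqref{eq:h}, $b_j\le h_j$ for $j\le n$. Hence \eqref{eq:b2}, or \eqref{eq:free} in the case of the seed, gives
\begin{equation}\label{eq:bj}
[b_{j+1}]_{\omega_{j+1}}\le Cj^2m_jK_{j+1}.
\end{equation}
Let $S_{j+1}^\pm$ be the restriction of $S_{j+1}$ to $\{\pm v_1\ge8r_{j+1}/j\}$. We say that $S_{j+1}$ is \emph{active} if
\[
\|S_{j+1}^\pm\|\ge\tfrac45m_{j+1}=\tfrac35m_j\qquad\text{for both signs.}
\]

\begin{lem}[An active source destroys the next sheet]\label{lem:A}
If $S_{j+1}$ is active, then $\|p_j(\theta+\tau_j)\|_1\le m_j/10$.
\end{lem}

\begin{proof}
Put $t_1=\theta+\tau_j$ and $p_j^\pm=p_j\one_{\{\pm x>0\}}$. We show that $\|p_j^+(t_1)\|_1\le m_j/20$. The other sign is treated in the same way. Suppose that this fails, and let $b$ be the restriction of $b_{j+1}$ to $\{v_1\ge8r_{j+1}/j\}$. By \eqref{eq:balance} and \eqref{eq:dec},
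\begin{equation}\label{eq:count}
\tfrac35m_j\le\|S_{j+1}^+\|=\|b(t_1)\|_1+N_j(b,p_j)+N_j(b,E_j)+N_j(b,F_{j+1}).
\end{equation}

\emph{Step 1: The sheet is opaque.} Let $(t_0,x_0,v)$ lie in the support of $S_{j+1}^+$, and let $X(t)=x_0+(t-t_0)v_1$. For $w\in B(u_j,d_j^2)$, put $Y_w(t)=X(t)+(t_1-t)w_1$. As $p_j$ is nonincreasing along free trajectories,
\[
p_j(t,X(t),w)\ge p_j(t_1,Y_w(t),w),\qquad t_0\le t\le t_1.
\]
By \eqref{eq:supp}, $Y_w(t_0)\le d_j/2+d_j^2$. Since $t_1-t_0\ge\tau_j/2$ and $v_1\ge8r_{j+1}/j$, we also have $Y_w(t_1)\ge-d_j/2+4d_j$. Thus $Y_w$ runs through the interval $[d_j-d_j^2,2d_j+d_j^2]$, which carries $p_j^+(t_1)$. It does so with speed $v_1-w_1\le3r_{j+1}$. Moreover, $|v-w|\ge r_j/2$. Therefore
\[
\int_{t_0}^{t_1}\ell_f(t,X(t),v)\dd t\ge\frac{r_j}2\cdot\frac{\|p_j^+(t_1)\|_1}{3r_{j+1}}\ge\frac{m_jr_j}{120\,r_{j+1}}=\frac j{120}.
\]
It follows that $\|b(t_1)\|_1\le e^{-j/120}\|S_{j+1}\|=o(1)m_j$.

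\emph{Step 2: The sheet cannot stop that many particles.} During $I_j$, the function $b$ is supported in $-d_j/2\le x\le(2j+1)d_j$, so it does not meet $p_j^-$. By \eqref{eq:balance},
\[
N_j(b,p_j)=N_j(p_j^+,b)\le N_j(p_j^+,f)\le m_j/2.
\]

\emph{Step 3: The other collisions are rare.} Lemma~\ref{lem:E} gives $N_j(b,E_j)=o(1)m_j$. Since $|v-w|\le r_{j+1}\omega_{j+1}(v)\omega_{j+1}(w)$, we deduce from \eqref{eq:bj}, Lemma~\ref{lem:F} and \eqref{eq:sc1} that
\[
N_j(b,F_{j+1})\le C\tau_jr_{j+1}\cdot j^2m_jK_{j+1}\cdot m_j\le Cj^7m_j^2=o(1)m_j.
\]
Now \eqref{eq:count} gives $\frac35\le\frac12+o(1)$, which is false for large $J$.
\end{proof}

\begin{lem}[A destroyed sheet is an active source]\label{lem:B}
If $j>J$ and $\|p_j(\theta+\tau_j)\|_1\le m_j/10$, then $S_j$ is active.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:quiet} and \eqref{eq:balance}, $N_j(p_j,f)\ge0.89\,m_j$. We show that most of these collisions are with slow particles of $F_{j+1}$. Let $v\in B(u_j,d_j^2)$. Then $\tau_j\ell_{E_j}(v)=o(1)$ by Lemma~\ref{lem:E}, and $\ell_{p_j}(v)\le d_j^2K_j=o(1)$. For $|w|>r_j/j$, we have $|v-w|\le3j|w|\le3j^6r_j^{-5}|w|^6$. By \eqref{eq:b1} and \eqref{eq:sc1},
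\[
\tau_j\int_{|w|>r_j/j}|v-w|F_{j+1}(w)\dd w\le Cj^6\Big(\frac{r_{j+1}}{r_j}\Big)^5\tau_jr_{j+1}K_{j+1}\le Cj^6m_j^5=o(1).
\]
In view of \eqref{eq:dec}, we conclude that
\[
\|S_j\|=2N_j\big(p_j,F_{j+1}\one_{\{|v|\le r_j/j\}}\big)\ge2\,(0.89-o(1))\,m_j.
\]

If $v\in B(u_j,d_j^2)$ and $|w|\le r_j/j$, the interval in \eqref{eq:unif} has length at least $r_j/2$, and its centre has modulus at most $r_j/j$. Hence each of the events $\pm v_1'\ge8r_j/(j-1)$ has probability at least $\frac12-C/j$. By \eqref{eq:weak}, $\|S_j^\pm\|\ge(0.89-o(1))m_j\ge\frac45m_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:chain}]
The seed is active, because $\|S_{n+1}^\pm\|\ge(1-C/n)m_{n+1}$. Descending induction with Lemmas~\ref{lem:A} and~\ref{lem:B} gives $\|p_j(\theta+\tau_j)\|_1\le m_j/10$ for all the indices considered. Since $|A_j|=4d_j$, Lemma~\ref{lem:E} gives $\mu_j(E_j)=o(1)m_j$. Since $|v|\ge r_j/2$ on $B(u_j,r_j/2)$, Lemma~\ref{lem:F} gives $\mu_j(F_{j+1})\le C(r_{j+1}/r_j)^2m_j=o(1)m_j$. The claim follows from \eqref{eq:dec}.
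\end{proof}

\section{Passage to the limit}

We fix $J$ so large that the preceding results and the conditions on $a$ in Theorem~\ref{thm:main} hold. Two more uniform bounds are needed to make the limits admissible.

\begin{lem}[Entropy]\label{lem:entropy}
There are $\delta_n\to0$ such that $f=f^{n,\theta}$ satisfies
\[
H(f(t))+\int_0^tD(f)\dd s\le H(g+a)+\delta_n,\qquad0\le t\le T.
\]
\end{lem}

\begin{proof}
At each point, $g+\sum_{j=J}^na_j$ equals either $g$ or $g+a$. By \eqref{eq:small} and dominated convergence, its entropy tends to $H(g+a)$. It remains to bound the jump at time $\theta$. For $\psi\ge0$ and $0<\lambda<1$, convexity gives
\[
H(\psi+a_n^*)\le H(\psi)+H(a_n^*)-\|\psi\|_1\log(1-\lambda)-\|a_n^*\|_1\log\lambda.
\]
We take $\lambda=m_n$ and use $H(a_n^*)\le Cn^2m_n$.
\end{proof}

Mass and energy are bounded, and they control the negative part of $f\log f$. Hence $\int f|\log f|\dd(x,v)$ and $\int_0^TD(f)\dd t$ are bounded uniformly in $n$, $\theta$ and $t$.

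\begin{lem}[Number of collisions]\label{lem:coll}
Uniformly in $n$ and $\theta$,
\[
\int_0^T\!\int e^{\alpha(|v|^2+|w|^2)}|v-w|f(v)f(w)\dd(x,v,w)\dd t\le C.
\]
\end{lem}

\begin{proof}
If $\max(|v|,|w|)\ge1$, then $|v-w|\le2(|v|^6+|w|^6)$. By Proposition~\ref{prop:bounds}, this region contributes at most $4\|q_0\|_\infty\|R_0\|_{L^1_{t,x}}\le C$. It therefore suffices to bound the integral $N$ obtained by omitting the exponential. We treat $(0,\theta)$ and $(\theta,T)$ separately. Let $N'$ be defined as $N$ with $|v_1-w_1|$ in place of $|v-w|$, and let
\[
Z=\int|v-w|\,\big|f(v')f(w')-f(v)f(w)\big|\dd(t,x,v,w,\sigma).
\]
These quantities are finite. The inequality $4(\sqrt y-\sqrt z)^2\le(y-z)\log(y/z)$ and the Cauchy--Schwarz inequality give $Z\le2(N\int D(f)\dd t)^{1/2}\le C\sqrt N$. Next, $|v-w|=2\int|v_1'-w_1'|\dd\sigma$. We insert this in $N$, replace $f(v)f(w)$ by $f(v')f(w')$ and change variables, to obtain $N\le2N'+2Z$.

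To bound $N'$, let $\eta\ge0$ be a mollifier on $\T$, and let $\zeta$ be periodic with $\zeta'=\eta-1$ and $|\zeta|\le1$. The functional
\[
\mathcal I(t)=\int\zeta(x-y)\operatorname{sgn}(v_1-w_1)f(t,x,v)f(t,y,w)\dd(x,y,v,w)
\]
is bounded by the square of the mass. By \eqref{eq:B}, $\mathcal I'(t)$ differs from
\[
\int\big(\eta(x-y)-1\big)|v_1-w_1|f(t,x,v)f(t,y,w)\dd(x,y,v,w)
\]
by at most $C\|Q^+(f,f)-\ell_ff\|_{L^1_{x,v}}$. The term with $-1$ is bounded by the mass and the energy. We integrate in time and let $\eta$ tend to the Dirac mass, which is allowed because $Wf$ is bounded. This gives $N'\le C+CZ$. Hence $N\le C+C\sqrt N$, and so $N\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:DL}, a subsequence of $f^{n,T}$ converges in $C([0,T];L^1_{x,v})$ to a renormalised solution $f^T$ with initial value $g+a$. We keep this subsequence.

Let $\theta<T$. Then $f^{n,\theta}=f^{n,T}$ on $[0,\theta)$, and
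\[
f^{n,\theta}(\theta)=f^{n,T}(\theta)+a_n^*\longrightarrow f^T(\theta)\qquad\text{in }L^1_{x,v}.
\]
We apply Theorem~\ref{thm:DL} on $[\theta,T]$. Along a further subsequence, $f^{n,\theta}$ converges, uniformly in $t$ with values in $L^1_{x,v}$, to a function $f^\theta\in C([0,T];L^1_{x,v})$. This function equals $f^T$ on $[0,\theta]$ and is a renormalised solution on $[\theta,T]$.

For each $\theta\in[0,T]$, we may assume that the convergence also holds almost everywhere. Fatou's lemma, Proposition~\ref{prop:bounds}, Lemma~\ref{lem:coll} and \eqref{eq:weak} give \eqref{eq:adm}. Thus $f^\theta$ solves \eqref{eq:B} in the sense of distributions on $(0,\theta)$ and on $(\theta,T)$, and by continuity in time on $(0,T)$. Lemma~\ref{lem:entropy}, the lower semicontinuity of $H$ and Fatou's lemma for $D$ give \eqref{eq:H}. Hence $f^\theta$ is admissible.

Let $\theta<\theta'\le T$, and let $j\ge J$ be so large that $\theta+\tau_j<\theta'$. Propositions~\ref{prop:quiet} and~\ref{prop:chain} apply for all $n\ge j$. In the limit,
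\[
\mu_j\big(f^\theta(\theta+\tau_j)\big)\le m_j/5<0.99\,m_j\le\mu_j\big(f^{\theta'}(\theta+\tau_j)\big).
\]
Since $\tau_j\to0$ and $f^\theta=f^T=f^{\theta'}$ on $[0,\theta]$, we obtain \eqref{eq:branch}.

Finally, $f^{n,0}$ and $f^{n,T}$ are bounded solutions on the whole of $[0,T]$. Their initial energies converge by construction. Their initial entropies converge by Lemma~\ref{lem:entropy} and lower semicontinuity.
\end{proof}

\appendix
\section{Construction of bounded solutions}\label{app}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
\emph{Step 1: Local existence.} By \eqref{eq:energy}, $\jap v\le\jap{v'}\jap{w'}$ and $W(v)\le e^{-\alpha|w|^2}W(v')W(w')$. Hence
\[
W|Q^+(\psi,\tilde\psi)|\le C\jap v\|W\psi\|_\infty\|W\tilde\psi\|_\infty,\qquad|\ell_\psi|\le C\jap v\|W\psi\|_\infty.
\]
In particular, the exponential factors in $\Sigma(t,t')$ associated with $f,\tilde f\ge0$ differ by at most $C(t-t')\jap v\|W(f-\tilde f)\|_\infty$. We also have
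\begin{equation}\label{eq:W}
\jap v^kW(t,v)\le C(t-t')^{-k/2}W(t',v),\qquad t'<t,\quad k=1,2.
\end{equation}
Let $X_0=\|W(s)\psi\|_\infty$, and consider the set of $f\ge0$ on $[s,s+\delta]$ with $\|Wf\|_\infty\le2X_0$. On this set, the right-hand side of \eqref{eq:mild} has norm at most $X_0+C\sqrt\delta X_0^2$ and Lipschitz constant at most $C(\sqrt\delta X_0+\delta X_0^2)$. The contraction principle gives existence and uniqueness for a time that depends only on $X_0$ and $\alpha$.

\emph{Step 2: Continuation.} Since $|v-w|=|v'-w'|\le\jap{v'}\jap{w'}$, we have $|v-w|W(v)\le\jap vW(v')W(w')$. By symmetry, $Q^+(f,f)$ is twice the integral over $\sigma\cdot(v-w)>0$. On this set, for fixed $v$ and $\sigma$, the map $w\mapsto w'$ is injective with Jacobian $\frac18(1+\sigma\cdot\frac{v-w}{|v-w|})\ge\frac18$. Thus
\[
WQ^+(f,f)\le16\jap v\,\|Wf\|_{L^\infty_v}\,[f]_{\jap v^6}.
\]
If $[f]_{\jap v^6}\le\Lambda$, then by \eqref{eq:W} the norm $X(t)=\|W(t)f(t)\|_\infty$ satisfies
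\[
X(t)\le X_0+C\Lambda\int_s^t(t-t')^{-1/2}X(t')\dd t'.
\]
Hence $X$ stays bounded, and Step 1 shows that $s^*=1$.

\emph{Step 3: Conservation laws and entropy.} Differentiating \eqref{eq:mild} along free trajectories gives \eqref{eq:B}. The conservation laws follow from \eqref{eq:weak} and the Gaussian bound. Let $f_\delta=f+\delta e^{-|v|^2}$. On a compact time interval, $f_\delta$ solves \eqref{eq:B} up to an error of order $\delta$ in $L^1(\jap v^2\dd x\dd v)$, and $|\log f_\delta|$ is bounded by a multiple of $|\log\delta|+\jap v^2$. The chain rule along trajectories and the usual symmetrisation give the entropy identity for $f_\delta$, up to an error of order $\delta|\log\delta|$. We let $\delta\to0$, using dominated convergence for $H$ and Fatou's lemma for $D$.
\end{proof}

\end{document}
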